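\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,mdframed}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{Frame}[1]{\begin{mdframed}[frametitle={#1},frametitlerule=true]}{\end{mdframed}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cm}{c_{\max}}
\newcommand{\val}{\mathrm{val}}

\title{Weighted Maximum Independent Set of Convex Objects:\\ A Quasi-Polylogarithmic Approximation in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given $n$ weighted convex polygons in the plane, we want a pairwise disjoint subfamily of largest total weight. Even for unweighted line segments, the best approximation ratio known in polynomial time has been $n^{\epsilon}$, due to Fox and Pach (2011).

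We give a randomized polynomial-time algorithm with ratio $2^{O((\log\log n)^6)}$. It handles arbitrary weights and arbitrary convex polygons, including segments, with no assumption on size, fatness or orientation. To our knowledge this is the first $n^{o(1)}$-approximation in polynomial time. The main step is to show that a large independent set can be separated by a hierarchy of regions, each of which is described by $O(\log n)$ \emph{bits} although it may have almost $\log n$ sides.
\end{abstract}

\section{Introduction}

The Maximum Independent Set (\textsf{MIS}) problem for geometric objects asks for a largest family of pairwise disjoint objects. Its weighted version (\textsf{WMIS}) models scheduling, map labelling and frequency assignment. General graphs admit no $n^{1-\epsilon}$-approximation unless $\mathsf{NP}=\mathsf{ZPP}$ \cite{Has99}, so the basic question is how much the geometry helps.

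It helps a great deal when the objects are fat or aligned. Intervals can be handled exactly, and disks and squares have a PTAS \cite{EJS05,Cha03}. Axis-parallel rectangles have a constant-factor approximation \cite{Mit21}, and an $O(\log\log n)$-approximation with weights \cite{CW21}.

Far less is known for thin objects in arbitrary directions. For line segments, Agarwal and Mustafa \cite{AM06} obtained the ratio $n^{1/2+o(1)}$, and Fox and Pach \cite{FP11} improved it to $n^{\epsilon}$ for every fixed $\epsilon>0$. In quasi-polynomial time the ratio drops to $1+\epsilon$, even for general polygons \cite{AHW19}. We are not aware of any later improvement in polynomial time.

\textbf{Space and Time.}
Our starting point is the work of Bakshi, Chepurko and Woodruff \cite{BCW19}, who asked how well geometric \textsf{WMIS} can be approximated with limited memory. They gave constant-factor estimates for unit intervals and unit disks in turnstile streams. Such results cannot extend to general convex objects, since a constant factor for segments already requires linear space \cite{BKO22}. For these objects the problem is poorly understood even after the whole input has been stored. We address that question, and our resource is time.

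\begin{table}[h]
\centering
\begin{tabular}{|c|c|c|c|}
\hline
Objects & Ratio & Time & Reference\\ \hline
Segments, unit weight & $n^{1/2+o(1)}$ & polynomial & \cite{AM06}\\ \hline
Segments, unit weight & $n^{\epsilon}$ & polynomial for fixed $\epsilon$ & \cite{FP11}\\ \hline
Polygons, arbitrary weight & $1+\epsilon$ & $2^{\mathrm{poly}(\log n,1/\epsilon)}$ & \cite{AHW19}\\ \hline
Convex polygons, arbitrary weight & $2^{O((\log\log n)^6)}$ & polynomial & Thm \ref{thm:main}\\ \hline
\end{tabular}
\caption{Approximation ratios for objects that need not be fat or axis-parallel. Segments count as convex polygons.}
\end{table}

\subsection{Our Contributions}

\begin{enumerate}
\item \textbf{Segments and Convex Polygons.} We give a polynomial-time $2^{O((\log\log n)^6)}$-approximation for \textsf{WMIS} (Theorem \ref{thm:main}). The logarithm of the ratio thus falls from $\epsilon\log n$ to $\mathrm{poly}(\log\log n)$.

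\item \textbf{Regions with Short Descriptions.} Geometric dynamic programs usually spend $\Theta(\log n)$ bits on each side of a region. We name a side relative to an earlier region, and charge its bits to the number of input objects that are ruled out soon afterwards.

\item \textbf{Cuts with Unequal Prices.} Some sides need many more bits than others. We prove a separator theorem in which the loss depends on the average price of an object and not on the largest price (Theorem \ref{thm:route}).
\end{enumerate}

The result is asymptotic, and the exponent of the running time is a large absolute constant. We do not obtain a constant or polylogarithmic ratio.

\section{Related Work}

The algorithm of Fox and Pach \cite{FP11} uses separators when the intersection graph is sparse and large bicliques when it is dense. It applies to curves that pairwise cross a bounded number of times. Dynamic programming over regions, analysed through balanced cuts that destroy little weight, is due to Adamaszek, Har-Peled and Wiese \cite{AHW19}. This is the framework we use. Chuzhoy and Ene \cite{CE16} reduced its running time to $n^{O((\log\log n/\epsilon)^4)}$ for unweighted axis-parallel rectangles, by aligning regions with grids. Their work is the closest to ours in aim.

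Several of our tools are borrowed. The reduction to objects that meet one line is from \cite{AKS98}. Enclosing disjoint convex sets in polygons with few sides is classical; see \cite{ERS90}. Naming an element by its position in a shared random list is standard in message compression \cite{HJMR10}. Shrinking a set of candidates with few bits per step appears in \cite{BLT14,BKMS21}. Our schedule of references is the binary counter of \cite{BS80}. The proof of the separator theorem ends with a discrete form of Besicovitch's inequality and of Gromov's filling radius argument \cite{Gro83}. Apart from elementary facts on planar graphs, the only result we use without proof is the cutting lemma \cite{Cha93}.

\section{Notation and Problem Definitions}

Logarithms are in base $2$. Polygons are closed and have rational vertices.

\begin{definition}[Weighted Maximum Independent Set]
The input is a family of $n$ convex polygons, possibly degenerate, with positive weights. A subfamily is \emph{independent} if its members are pairwise disjoint. We write $\beta$ for the largest weight and $\alpha$ for the largest size of an independent subfamily.
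\end{definition}

\begin{definition}[Stabbed Instance]
A \emph{stabbed instance} is a set $V$ of $n$ unweighted convex polygons, each with at most $19$ edges. The interior of each polygon meets the $y$-axis, which we call the \emph{axis}. The $2n$ leftmost and rightmost $x$-coordinates are distinct.
\end{definition}

For $u\in V$, fix a segment from a leftmost point of $u$ to a rightmost point. It meets the axis at the \emph{base} $y(u)$, which splits it into a left \emph{arm} $A_-(u)$ and a right arm $A_+(u)$. For a side $\sigma\in\{-,+\}$, the \emph{reach} $r_\sigma(u)>0$ is the horizontal extent of $A_\sigma(u)$.

An \emph{obstacle} is a compact polygonal set with $O(1)$ edges, for example a segment. Let $\cO$ be a finite set of obstacles. A \emph{face} of $\cO$ is a component of the plane minus the obstacles. A \emph{lane} of $\cO$ is a component of the axis minus the obstacles. We write $V(F)$ for the set of polygons contained in $F$.

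\section{Technical Overview}

This section explains the main ideas. Complete proofs are in the appendix.

\subsection{Segments and Convex Polygons}

\begin{theorem}[Theorem \ref{thm:main}, informal]
\textsf{WMIS} of convex polygons has a randomized polynomial-time $2^{O((\log\log n)^6)}$-approximation.
\end{theorem}

At the cost of a factor $O(\log^2 n)$ we may assume that the instance is stabbed. Fix an optimal solution $I$.

\textbf{A na\"ive dynamic program.}
A closed curve that follows $W$ arms of members of $I$, and otherwise moves vertically, can split $I$ evenly while destroying about a $1/W$ fraction of it. There are $\log n$ levels of recursion, so $W$ should be close to $\log n$. However, each arm takes $\log n$ bits to name. A table of polynomial size therefore allows only constant $W$, which gives the ratio $n^{\epsilon}$.

\textbf{A refined attempt.}
The curve does not need the arm of $v\in I$ itself. It can use a \emph{proxy}: any arm that starts nearby, is at least as long, and meets very little of $I$. Suppose that $v$ lies in a region $F$ now, and in a much smaller region $F'$ a little later. Every polygon in $F'$ that starts in the lane of $v$ and reaches at least as far as $v$ is a proxy. If $F$ has $N$ such polygons and $F'$ has $N'$, then a proxy can be named with about $\log(N/N')$ bits. These costs telescope to $O(\log n)$ over the lifetime of $v$.

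A name is now relative to an earlier region, which must be described as well. We keep these chains short in two ways. First, by planarity, almost every region touches at most two old obstacles after $O(\log\log n)$ levels of cutting, so the others can be forgotten. Second, we choose the earlier region by a binary counter, so that each chain has $O(\log\log n)$ links.

Some segments have no cheap proxy. We enclose each of them in a slightly larger obstacle from a small precomputed family. If this would destroy a noticeable part of the solution, then that part lies in a much smaller set of candidates, and we restrict attention to it. Each such restriction costs a polylogarithmic factor, and it can happen only $\mathrm{poly}(\log\log n)$ times.

\subsection{Cuts with Unequal Prices}

\begin{theorem}[Theorem \ref{thm:route}, informal]
Suppose that following $v$ costs $c(v)$ and destroying $v$ costs $h(v)$. Then there is a balanced closed curve for which both total costs are about $\sqrt{\sum_v h(v)c(v)}$.
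\end{theorem}

With equal prices one can take a random sample and apply a planar separator theorem. With unequal prices this fails, because a separator can avoid the few sampled expensive objects and still cross all the others. We replace sampling by an extremal packing of clusters, which guarantees that \emph{every} cheap curve destroys little. An area argument then shows that some cheap curve is balanced.

\appendix
\newpage
\noindent{\Huge\textbf{Appendix}}

\section{Weighted Independent Set of Convex Polygons}

In this section we state the main theorem and reduce it to stabbed instances.

\begin{theorem}\label{thm:main}
There is a randomized algorithm that, given $n$ weighted convex polygons, outputs an independent subfamily with the following guarantees:
\begin{enumerate}
\item With probability at least $1-1/n$, its weight is at least $\beta/2^{O((\log\log n)^6)}$.
\item The running time is polynomial in the size of the input.
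\end{enumerate}
\end{theorem}

The remaining sections prove the following special case.

\begin{theorem}\label{thm:stabbed}
For a stabbed instance, one can find in polynomial time an independent set that has size at least $\alpha/2^{O((\log\log n)^6)}$ with probability at least $1/2$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
To \emph{inflate} a family, replace each polygon by its Minkowski sum with a tiny axis-parallel square centred at the origin. Suitable sizes, with polynomially many bits, preserve the intersection graph and make the extreme $x$-coordinates distinct. We begin by inflating the input.

Discard the polygons whose weight is below a $1/(2n)$ fraction of the largest weight. This loses at most $\beta/2$. Split the rest into $O(\log n)$ classes, within which weights differ by a factor of at most $2$.

Within a class, take a vertical line that has half of the extreme $x$-coordinates strictly on each side. The polygons that meet it form a \emph{group}, and we recurse on both sides. The recursion has depth $O(\log n)$, and groups of equal depth lie in disjoint slabs. We will solve each group as an unweighted instance and return the best union over one class and one depth. This loses a factor $O(\log^2n)$.

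It remains to bound the number of edges. For each disjoint pair $u,v$ in a group, fix disjoint closed half-planes $H_{uv}\supseteq u$ and $H_{vu}\supseteq v$. A \emph{hull} of $u$ is the intersection of the bounding box of $u$ with at most $11$ half-planes $H_{uv}$. There are $n^{O(1)}$ hulls, each with at most $15$ edges. Disjoint hulls belong to distinct, disjoint polygons.

Conversely, let $I$ be independent. Call two members neighbours if they are consecutive on some vertical line. This graph is planar, so at least half of the members have at most $11$ neighbours. Let $Q_u$ be the bounding box of $u$ intersected with $H_{uv}$ for all neighbours $v$. A vertical line meets $Q_u$ exactly when it meets $u$. On such a line, consecutive members $u,v$ give disjoint intervals $Q_u,Q_v$, in the same order as $u,v$. Hence all the sets $Q_u$ are pairwise disjoint, and at least $|I|/2$ of them are hulls.

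After inflation and translation, the hulls form a stabbed instance. We apply Theorem \ref{thm:stabbed} to it $O(\log n)$ times and keep the best answer.
\end{proof}

\section{Cuts with Unequal Prices}

This section is purely combinatorial. Let $J$ be a finite set of \emph{items}, ordered from bottom to top. The first and last items are the \emph{sentinels}. For each side $\sigma$, the items have distinct positive reaches $r_\sigma$, and the sentinels have the two largest. Each item has a \emph{price} $c(v)\in\{1,16,16^2,\dots,\cm\}$ and a \emph{load} $h(v)\in[0,c(v)]$. Items of price $16^i$ form \emph{class} $i$. The sentinels have price $\cm$ and load $0$.

\begin{definition}[Walls and Routes]
A \emph{wall} between items $a\ne b$ is a tuple $(a,b,\sigma,x)$ with $0\le x\le\min(r_\sigma(a),r_\sigma(b))$. It \emph{crosses} the items $z$ strictly between $a$ and $b$ that have $r_\sigma(z)\ge x$. It is a \emph{left} wall if $\sigma=-$.

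A \emph{route} is a sequence of items, called stops, in which consecutive stops are joined by walls. It is \emph{closed} if the sequence is cyclic. Its price is the total price of its stops, with multiplicity. It \emph{touches} its stops and the items that its walls cross. The load it touches counts each item once.

The \emph{parity} of an item $z$ with respect to a closed route is the number, modulo $2$, of left walls of the route that have exactly one end strictly below $z$.
\end{definition}

\begin{theorem}\label{thm:route}
Suppose that $K\ge10\cm$ and $\sum_v h(v)c(v)\le K^2$. Let $\mu$ be a probability measure on $J$ with $\mu(v)\le h(v)/K$ for all $v$. Then there is a closed route with the following guarantees:
\begin{enumerate}
\item Its price is at most $159K$.
\item It touches load at most $319K(1+\log_{16}\cm)$.
\item The items of each parity have $\mu$-measure at most $4/5$.
\end{enumerate}
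\end{theorem}

\subsection{Clusters}

\begin{definition}[Cluster]
A \emph{$j$-cluster} is a route of price at most $3\cdot16^j$, whose \emph{members} are the items of class at most $j$ that it touches. We require that the members of class $j$ have total load at least $16^j$, and that the members of each single class have total load at most $3\cdot16^j$. Each sentinel on its own also counts as a cluster of the highest class.

A \emph{packing} is a set of clusters, including the two sentinel clusters, in which no cluster touches a member of another.
\end{definition}

Clusters in a packing have disjoint sets of members. Fix a packing with as many clusters of the highest class as possible, subject to that as many of the next class as possible, and so on. Let $Q$ be the set of all members. A wall between two items of $Q$ is \emph{free} if it crosses no item of $Q$.

The \emph{hub} of a $j$-cluster $Z$ is its first stop. For each member $a$, fix a route from the hub to $a$: follow $Z$ until it touches $a$, and shorten the last wall if necessary. This route has price at most $4\cdot16^j$. A \emph{visit} to $Z$ goes from a member to the hub and on to a member, along these routes. Its price is at most
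\[
\kappa(Z):=8\cdot16^j\le K .
\]
A \emph{tour} is a route that alternates between visits and free walls. A \emph{stretch} is a run of consecutive visits and free walls in a tour. Its \emph{cost} is the sum of $\kappa$ over its visits. It touches the items that its visits touch or its free walls cross.

\begin{lemma}\label{lem:stretch}
For every class $i$:
\begin{enumerate}
\item[(a)] A stretch of cost at most $16^i$ touches class-$i$ load less than $16^i$.
\item[(b)] A stretch of cost $X$ touches class-$i$ load at most $16^i+2X$.
\end{enumerate}\end{lemma}

\begin{proof}
Put $u=16^i$. Call a visit \emph{high} if its cluster has class at least $i$, and \emph{low} otherwise. High visits cost at least $8u$, and low visits cost at most $u/2$.

We first show that (a) implies (b) for the same $i$. Let $X_1$ and $X_0$ be the total costs of the high and low visits. Every class-$i$ item touched by a high visit is a member of its cluster, so the high visits contribute at most $3X_1/8$. Removing them leaves at most $1+X_1/(8u)$ stretches. Split each of these greedily into stretches of cost at most $u$, all but the last of which cost more than $u/2$. By (a), the total load is at most
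\[
3X_1/8+u\bigl(1+X_1/(8u)+2X_0/u\bigr)\le u+2X .
\]

Now let $i$ be the least class for which (a) fails, and take a stretch that violates it. All its visits are low, so the class-$i$ items it touches lie outside $Q$ and are crossed by its walls. Trim it to a route that starts at the first such item and ends as soon as the touched class-$i$ load reaches $u$.

This route has price at most $3u$, and it touches class-$i$ load between $u$ and $2u$. By (b) for smaller classes, it touches load at most $3u$ in each smaller class. It is therefore an $i$-cluster. It touches no member of a cluster of class at least $i$, because it consists of parts of free walls and low visits. Conversely, such a cluster touches no member of the new one, since every item of class at most $i$ that it touches is its own member.

We may thus add the new cluster and delete all clusters of class less than $i$. This contradicts the choice of the packing.
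\end{proof}

\subsection{A Short Balanced Tour}

Define a multigraph $G$ on $Q$. For each side $\sigma$, join $a$ and $b$ if all items of $Q$ between them have smaller $\sigma$-reach than both. We regard this edge as the free wall with $x=\min(r_\sigma(a),r_\sigma(b))$.

The edges of one side triangulate the polygon whose vertices are the items of $Q$ in order. Indeed, the sentinels are joined, and an edge $ab$ with items of $Q$ between its ends forms a triangle with the one of largest reach. Glue the two triangulations together, with one digon for each consecutive pair of $Q$ and one \emph{outer} digon for the sentinels. This divides a sphere into triangles and digons, which we call \emph{cells}. Each edge lies in exactly two cells.

Each cluster induces a connected subgraph of $G$. To see this, note that the items of $Q$ along any of its walls are members, and that consecutive ones are adjacent.

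Identify the members of each cluster, keeping all edges. Give an edge between clusters $Z,Z'$ the length $(\kappa(Z)+\kappa(Z'))/2\le K$, and let $d$ be the shortest-path distance. A closed walk of length $X$ gives a closed tour of cost $X$. The members of a $j$-cluster other than a sentinel have $\sum h(v)c(v)\ge16^{2j}$. Hence
\begin{equation}\label{eq:area}
\sum_Z\kappa(Z)^2\le64K^2+128\cm^2\le66K^2 .
\end{equation}

Fix a root cluster and a shortest-path tree, and let $f$ be the distance from the root. For a cluster $a$ and $t\ge0$, let $a(t)$ be the last cluster with $f\le t$ on the tree path from the root to $a$.

\begin{lemma}\label{lem:thin}
If clusters $a$ and $b$ are adjacent, then $d(a(t),b(t))\le53K$ for all $t\ge0$.
\end{lemma}

\begin{proof}
If $t\le17K$, the distance is at most $34K$. If $t\ge\min(f(a),f(b))$, then $a(t)$ is within $2K$ of $a$ and $b(t)$ is within $2K$ of $b$, so the distance is at most $5K$. Suppose that neither case holds and that the distance exceeds $53K$.

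Let $g=d(a(t),\cdot)$. Map each vertex of $G$ to the point $(f,g)\in\mathbb R^2$ of its cluster, and each edge to a straight segment. The closed walk from the root to $a$, across to $b$ and back maps to a closed polygonal curve. For $\tau\in(t-17K,t)$, this curve crosses the line $f=\tau$ exactly twice, once on each tree path. At the crossing on the path to $a$ we have $g\le18K$. At the other we have $g>53K-18K=35K$. So the curve winds an odd number of times around each point of the square
\[
(t-17K,\,t)\times(18K,\,35K),
\]
which has area $289K^2$.

Since clusters are connected, the walk lifts to a closed walk of $G$ with the same image. Modulo $2$, this is a sum of cell boundaries. Hence almost every point of the square lies in the convex hull of the image of some cell. That hull lies in the square of side $2\kappa(Z)$ centred at the image of $Z$, where $Z$ is the cluster of the cell with the largest $\kappa$. By \eqref{eq:area}, these squares have total area at most $264K^2$, a contradiction.
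\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:route}]
Call a closed walk \emph{short} if its length is at most $159K$. By Lemma \ref{lem:stretch}(b), the tour of a short walk satisfies the first two guarantees. Suppose that none satisfies the third. Then each short walk $\gamma$ has a \emph{majority parity} $m(\gamma)\in\mathbb F_2$, taken on a set of measure more than $4/5$.

Attach to each edge the routes from its two ends to their hubs. This shows that the parity of an item is a linear function, over $\mathbb F_2$, of the edges of the walk. Any five majority sets have a common item. Therefore:
\begin{equation}\label{eq:add}
\text{if at most five short walks sum to zero modulo $2$, then so do their values of $m$.}
\end{equation}

Consider the boundary of a cell. The routes to the hubs cancel in pairs. For a triangle, every item has parity $0$. For the digon of consecutive $a<b$ in $Q$, the odd items are those in $(a,b]$. Lemma \ref{lem:stretch}(a), applied to the free wall $(a,b,-,0)$, bounds their load by $3\cm$ and hence their measure by $0.3$. For the outer digon, every item other than the first is odd. Consequently
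\begin{equation}\label{eq:one}
\sum_{\text{cells }S}m(\partial S)=1 .
\end{equation}

Fix a shortest walk $[x,y]$ for each unordered pair of clusters, and write $a_i=a(iK)$. Then $a_0$ is the root, $d(a_i,a_{i+1})\le2K$, and there is an $M$ with $a_M=a$ for all $a$. For an edge $e$ between clusters $a$ and $b$, define
\[
q_i(e)=[a_i,b_i]+[b_i,b_{i+1}]+[b_{i+1},a_{i+1}]+[a_{i+1},a_i]\quad(0\le i<M),\qquad q_M(e)=e+[a,b].
\]
For a cell $S$, let $t_i(S)$ be the sum of $[a_i,b_i]$ over its edges $ab$ for $0\le i\le M$, and let $t_{M+1}(S)=\partial S$. By Lemma \ref{lem:thin}, all these closed walks are short. For $0\le i\le M$ we have, modulo $2$,
\[
t_i(S)+t_{i+1}(S)+\sum_{e\in\partial S}q_i(e)=0 .
\]
The walk $t_0(S)$ is empty, so \eqref{eq:add} gives $m(\partial S)=\sum_{e\in\partial S}\sum_{i=0}^Mm(q_i(e))$. Each edge lies in two cells, so the sum over all cells is $0$. This contradicts \eqref{eq:one}.
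\end{proof}

\section{An Algorithm for Stabbed Instances}

We may assume that $n$ exceeds a large constant, since smaller instances can be solved exactly. Set
\[
L=\log n,\quad \lambda=\lceil\log L\rceil,\quad K=L/\lambda^3,\quad R=L^8,\quad \theta=R^{-9},\quad D=\lfloor10^{-7}L/\lambda^5\rfloor .
\]
Let $\cm$ be the least power of $16$ that is at least $D$.

Add two horizontal segments as sentinels, one below and one above all polygons. On each side they reach further than every polygon, by different amounts. They have bases and arms but do not belong to $V$.

The \emph{basic segments} are the polygon edges, the arms, the axis segments between two bases, and the gates. The \emph{gate} of two arms on the same side is the vertical segment that joins them at the tip of the one with smaller reach. We omit segments of length zero. There are $O(n^2)$ basic segments.

\subsection{Thickening}

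A line \emph{crosses} a set if it meets the set without containing it.

\begin{theorem}[Cutting Lemma \cite{Cha93}]
Given a multiset of $m$ lines and $s\ge1$, one can partition the plane into $O(s^2)$ points and relatively open segments and triangles, possibly unbounded, each crossed by at most $m/s$ of the lines. The time is polynomial in $s$ and the input size.
\end{theorem}

\begin{lemma}\label{lem:thick}
For $C\subseteq V$, one can compute in polynomial time an indexed family $\cT(C)$ of $2^{O(D)}$ obstacles $T$, and sets $C_T\subseteq C$ with $|C_T|\le2^{-D}|C|$, such that the following holds. Every basic segment $e$ lies in some $T\in\cT(C)$ for which each polygon of $C$ that meets $T$ but not $e$ belongs to $C_T$.
\end{lemma}

We fix one such $T$ for each $e$, and call it the \emph{thickening} of $e$.

\begin{proof}
Use point--line duality in coordinates in which no basic segment is vertical. With $s=57\cdot2^D$, take one cutting for the edge lines of the polygons in $C$, and another for the lines dual to their vertices. Only polynomially many points are relevant: the endpoints of basic segments in the first cutting, and the duals of their lines in the second. Inside each part $\Delta$, choose a compact convex polygon $\Delta'$ with $O(1)$ vertices that contains the relevant points of $\Delta$.

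For parts $\Delta_1,\Delta_2$ of the first cutting and $\Delta_3$ of the second, define
\[
T=\mathrm{conv}(\Delta_1'\cup\Delta_2')\cap\bigcup\{\ell:\text{ the dual of the line }\ell\text{ lies in }\Delta_3'\}.
\]
The union is the region between the lower and upper envelopes of $O(1)$ lines, so $T$ is an obstacle. Let $C_T$ consist of the polygons of $C$ that have an edge line crossing $\Delta_1$ or $\Delta_2$, or a vertex whose dual crosses $\Delta_3$. Then $|C_T|\le3\cdot19|C|/s=2^{-D}|C|$, and there are $O(s^6)$ triples.

Given $e$, use the parts that contain its endpoints and the dual of its line. Then $e\subseteq T$. Let $u\in C\setminus C_T$ be disjoint from $e$. Every edge of the Minkowski difference $u-e$ is parallel to $e$ or has the outer normal of an edge of $u$. So there are two cases.
\begin{itemize}
\item The segment $e$ lies strictly beyond an edge line of $u$. Then so do $\Delta_1$, $\Delta_2$ and $T$.
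\item The polygon $u$ lies strictly on one side of the line of $e$. Then it lies strictly on one side of every line whose dual is in $\Delta_3$.
\end{itemize}
In both cases $u$ misses $T$.
\end{proof}

The \emph{container tree} has root $V$, and the children of a container $C$ are the nonempty sets $C_T$. Its depth is at most $L/D$, so it has $n^{O(1)}$ nodes. The \emph{universe} consists of the basic segments and the members of $\cT(C)$ for all containers $C$. It also has size $n^{O(1)}$.

\subsection{Codes}

Let $\pi$ be a uniformly random order of $V$. Consider an obstacle set $\cO$, a lane $Y$ of $\cO$, a side $\sigma$ and an integer $k$. Among the polygons that miss all obstacles and have their base in $Y$, take the $k$ of largest $\sigma$-reach, or all of them if there are fewer. Call this set $\mathrm{Top}(\cO,Y,\sigma,k)$.

A \emph{pointer} relative to $\cO$ is a tuple $(Y,\sigma,g,p)$. It names the $p$-th element of $\mathrm{Top}(\cO,Y,\sigma,2^g)$ in the order $\pi$. Lanes are numbered from the bottom, and integers are written in a self-delimiting binary encoding. If $|\cO|\le L$ and $g\le L+1$, the pointer has $O(\lambda+\log p)$ bits.

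\begin{definition}[Code]
A \emph{code} consists of a header and a sequence of blocks. The header names a container $C$ and at most two obstacles of the universe, using $O(L)$ bits. Each block lists a set of obstacles. An entry of a block is one of the following:
\begin{enumerate}
\item One of the header obstacles, using $O(1)$ bits.
\item A member of $\cT(C)$, using $O(D)$ bits.
\item An arm, axis segment or gate whose defining polygons are named by pointers. The pointers are relative to the set listed by the previous block, or to the empty set in the first block.
\end{enumerate}
The code \emph{describes} the set listed by its last block. A \emph{state} is a union of two sets, each described by a code of at most $bL$ bits. Here $b$ is the absolute constant of Lemma \ref{lem:follow}.
\end{definition}

\begin{Frame}{Algorithm 1: Dynamic Programming over Short Codes.}
\textbf{Input:} A stabbed instance $V$.
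\begin{enumerate}
\item Build the container tree and draw $\pi$.
\item Decode all bit strings of length at most $bL$, ignoring invalid ones. List all states and their faces.
\item Process the nonempty sets $U=V(F)$, for faces $F$ of states, in order of increasing size. Set
\[
\val(U)=\max\Bigl\{1,\ \max_{\text{states }\cO}\ \sum_{\substack{F'\text{ a face of }\cO\\ \emptyset\ne V(F')\subsetneq U}}\val(V(F'))\Bigr\},
\]
and store a corresponding subset of $U$. The value $1$ corresponds to a single polygon.
\end{enumerate}
\textbf{Output:} The set stored for $V$, which comes from the empty state.
\end{Frame}

There are $n^{O(1)}$ states, each with $O(L)$ obstacles, so the running time is polynomial. Distinct faces of a state are disjoint, so the output is always independent. Randomness is used only through the next lemma.

\begin{lemma}\label{lem:perm}
With probability at least $1/2$ the following holds. Let $\emptyset\ne A\subseteq B$ be any two sets of the form $\mathrm{Top}(\cdot)$, each defined by at most $L$ obstacles of the universe. Then $A$ has an element among the first $\lceil L^3|B|/|A|\rceil$ elements of $B$ in the order $\pi$.
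\end{lemma}

\begin{proof}
A fixed pair fails with probability at most $(1-|A|/|B|)^{L^3|B|/|A|}\le e^{-L^3}$. There are $2^{O(L^2)}$ pairs.
\end{proof}

\section{The Approximation Guarantee}

Fix an order $\pi$ as in Lemma \ref{lem:perm} and a maximum independent set $I$. We construct a tree with many leaves, and show that Algorithm 1 finds at least one polygon for each leaf. The construction uses $I$ and is only part of the analysis. For a measure $\nu$ on $I$ and a set $X\subseteq\mathbb R^2$, write $\nu[X]$ for the measure of the members of $I$ that meet $X$.

A node of the tree is a \emph{piece} $(\cO,F,C,P,\omega,\nu^-)$, where:
\begin{itemize}
\item $\cO$ is a set of at most $L$ obstacles of the universe, and $F$ is a face of $\cO$;
\item $C$ is a container, and $P$ is a nonempty subset of $I\cap V(F)\cap C$, with weights $\omega\ge1$;
\item $\nu^-$ is a measure on $I$ with $\nu^-[F]\le1/R$.
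\end{itemize}
The root is $(\emptyset,\mathbb R^2,V,I,1,0)$. The measure $\nu^-$ remembers polygons that have already been lost, which will be needed in Lemma \ref{lem:price}. The children of a piece are produced by one \emph{phase}.

\begin{Frame}{Procedure 2: One Phase of the Decomposition.}
\textbf{Input:} A piece $(\cO,F,C,P,\omega,\nu^-)$.
\begin{enumerate}
\item \emph{Jump.} While some $T\in\cT(C)$ has $\omega(P\cap C_T)\ge\theta\,\omega(P)$, replace $C$ by $C_T$, replace $P$ by $P\cap C_T$, and multiply $\omega$ by $1/\theta$.
\item \emph{Stop.} If some $v\in P$ has $\omega(v)\ge\theta\,\omega(P)$, the piece is a leaf with \emph{representative} $v$.
\item \emph{Price.} Put $\bar\omega=\omega/\omega(P)$. Let $\nu=\bar\omega+R\nu^-$ on the members of $I$ that meet $F$, and $\nu=0$ elsewhere. Thus $\nu[F]\le2$. Assign prices as in Section \ref{sec:cut}.
\item \emph{Cut.} Start with the single \emph{zone} $F$. While a zone $Z$ has $\nu[Z]>1/R$, split it into two zones by Lemma \ref{lem:cut}.
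\item \emph{Forget.} Let $F^*$ be a component of a final zone, and let $\cN$ be the set of obstacles added on the way to that zone. Discard $F^*$ unless it is a face of $\cN\cup\cO^*$ for some $\cO^*\subseteq\cO$ with $|\cO^*|\le2$. If it is kept, thicken the basic segments in $\cO^*$ and let $\cO'$ be the resulting union.
\item \emph{Reweight.} Put $\omega'(v)=(1+2p(v))\,\omega(v)$, where $p(v)=10^5\lambda^2c(v)/K+1/L$.
\end{enumerate}
\textbf{Output:} A child $(\cO',F',C,P\cap V(F'),\omega',\nu)$ for each kept $F^*$ and each face $F'\subseteq F^*$ of $\cO'$ that contains a member of $P$.
\end{Frame}

Prices will be at most $\cm\le16D$, so $p(v)\le1/2$. After Steps 1 and 2, every single polygon and every set $P\cap C_T$ has $\bar\omega$-weight less than $\theta$.

\subsection{A Single Cut}\label{sec:cut}

Along a path from the root, an \emph{epoch} begins at the first phase and at each phase that makes a jump. The container is fixed during an epoch. Number the phases of an epoch $1,2,\dots$, and let $j^-$ be $j$ with its lowest nonzero binary digit cleared. The \emph{reference} of phase $j$ is the obstacle set that phase $j^-$ passed to its child on this path. It is empty if $j^-=0$.

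\begin{definition}[Proxy]
A polygon $u\in V$ is a \emph{$\sigma$-proxy} for $v\in P$ if $r_\sigma(u)\ge r_\sigma(v)$ and
\[
\nu\bigl[A_\sigma(u)\cup\overline{y(u)y(v)}\bigr]\le\theta .
\]
\end{definition}

Let $c$ be the least power of $16$ such that $v$ has a left and a right proxy whose pointers, relative to the reference, have total length at most $c$. If $c$ exists and $c<\cm$, we call $v$ \emph{cheap}, set $c(v)=c$, and fix such proxies $u_-(v)$ and $u_+(v)$. Let $H(v)$ be the set of members of $I$ that meet either of the two sets in the definition. Then $v\in H(v)$ and $\nu(H(v))\le2\theta$.

All other members of $I$, and the sentinels, have $c(v)=\cm$, $u_\pm(v)=v$ and $H(v)=\{v\}$.

\begin{lemma}\label{lem:cut}
Let $Z\subseteq F$ be open with $\nu[Z]>1/R$. There are an obstacle set $\cN_Z$ and disjoint sets $Z_0,Z_1$, each a union of components of $Z\setminus\bigcup\cN_Z$, with the following guarantees:
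\begin{enumerate}
\item $\cN_Z$ can be listed with $O(K\lambda)$ bits in a block that follows the reference.
\item $\nu[Z_0]$ and $\nu[Z_1]$ are at most $0.9\,\nu[Z]$.
\item The members of $P$ that are contained in $Z$, but in neither $Z_0$ nor $Z_1$, have $\bar\omega$-weight at most
\[
\frac{638\lambda}{K}\sum_{v\in P\cap V(Z)}\bar\omega(v)c(v)+O(K\lambda\theta).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Put $B=6380K\lambda$. Call a member of $I$ \emph{heavy} if it meets $Z$ and has $\nu(v)>\nu[Z]\,\cm/(4B)$. There are at most $4B/\cm$ heavy polygons. Add the thickenings of their edges to $\cN_Z$, at a cost of $O(K\lambda)$ bits, and exclude their interiors from $Z_0$ and $Z_1$.

Let $J$ consist of the sentinels and the other members of $I$ that meet $Z$, ordered by their bases. If $\nu(J)\le\nu[Z]/2$, let $Z_0$ be what remains of $Z$ and let $Z_1=\emptyset$. Each heavy polygon and each thickening loses weight less than $\theta$, so the lemma holds. Otherwise let $\mu=\nu/\nu(J)$ on $J$.

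\emph{Choosing a route.} Give $v\in J$ the reaches $r_\sigma(u_\sigma(v))$, with ties broken by a small perturbation. Define
\[
\Lambda=K^2\theta+\sum_{v\in P\cap V(Z)}\bar\omega(v)c(v),\qquad
h(v)=\frac{K^2\,\bar\omega(v)}{2\Lambda}\,\mathbf 1[v\in P\cap V(Z)]+B\mu(v).
\]
The first term of $h(v)$ is at most $1/2$. The second is at most $\cm/2$, and for cheap $v$ it is at most $4BR\theta\le1/2$. Hence $h(v)\le c(v)$. Moreover $\sum_vh(v)c(v)\le K^2/2+B\cm\le K^2$, because $\cm=O(K/\lambda^2)$.

Theorem \ref{thm:route} gives a closed route of price at most $159K$ that touches load at most $319K\lambda$. The touched polygons have $\mu$-measure at most $1/20$. Those among them that lie in $P\cap V(Z)$ have $\bar\omega$-weight at most $638\lambda\Lambda/K$.

\emph{Drawing the route.} For a wall between $a$ and $b$ on side $\sigma$, go out along $A_\sigma(u_\sigma(a))$, follow the gate, and return to the axis along $A_\sigma(u_\sigma(b))$. When the side changes at a stop $v$, move along the axis between the bases of $u_-(v)$ and $u_+(v)$. This gives a closed curve $\Gamma$, which may intersect itself.

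Add the arms, gates and axis segments used to $\cN_Z$. Name those that involve only cheap stops by pointers, and thicken the others. Each stop $v$ is involved in $O(1)$ entries and can be charged $O(c(v))$ bits. This proves the first guarantee. For $i\in\{0,1\}$, let $Z_i$ be the set of remaining points of $Z$ around which $\Gamma$ has winding number $i$ modulo $2$.

\emph{Comparing the curve with the route.} Call $z\in J$ \emph{clear} if the route does not touch it and it lies in $H(v)$ for no stop $v$. Such a polygon misses all the arms and axis segments used. For each stop $v$, its base lies on the same side of $y(u_\sigma(v))$ as of $y(v)$.

Suppose that a clear $z$ meets the gate of a wall between $a$ and $b$. The part of $z$ between the axis and the line of the gate is convex and misses both arms. So it lies above one arm and below the other, and $z$ is between $a$ and $b$ in the order. Also, $r_\sigma(z)$ is at least the smaller reach of the two arms. Equality would make $z$ the owner of that arm, because reaches are distinct, and then $z\in H(a)\cup H(b)$. So the inequality is strict. Since $r_\sigma(u_\sigma(z))\ge r_\sigma(z)$, the wall crosses $z$, a contradiction.

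A clear polygon $z$ therefore misses $\Gamma$. Shoot a ray downwards from a point of $A_-(z)$ very close to the axis. It crosses $\Gamma$ once for each end of a left wall that is below $z$. So the winding number around $z$ is congruent modulo $2$ to the parity of $z$ with respect to the route. It follows that
\[
\nu[Z_i]\le(4/5+1/20)\,\nu[Z]+318K\theta\le0.9\,\nu[Z].
\]

Finally, a lost member of $P$ is touched, or heavy, or in $H(v)$ for a cheap stop $v$, or in $C_T$ for a thickening $T$ that was used. The last three kinds have total weight $O(K\lambda\theta)$, since $\bar\omega\le\nu$. This proves the third guarantee.
\end{proof}

The recursion in Step 4 has depth at most $8\log R\le64\lambda$, so it makes at most $R^8$ cuts. Each set $\cN$ in Step 5 takes $O(K\lambda^2)=o(L)$ bits to list. In particular $|\cO'|\le L$, and the children are valid pieces.

\subsection{Forgetting Old Obstacles}

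\begin{lemma}\label{lem:weight}
The total $\omega'$-weight of the children of a piece that is not a leaf is at least the weight $\omega(P)$ of that piece.
\end{lemma}

\begin{proof}
Jumps do not decrease $\omega(P)$. Zones of equal depth are disjoint. By Lemma \ref{lem:cut}, Step 4 therefore loses $\bar\omega$-weight at most
\[
64\lambda\cdot\frac{638\lambda}{K}\sum_{v\in P}\bar\omega(v)c(v)+O(R^8K\lambda\theta).
\]

Now consider Step 5. The edges of the obstacles in $\cO$ form an arrangement with $O(L^2)$ vertices and open edges, which we call \emph{features}. The features and the components of the final zones are pairwise disjoint connected polygonal sets. The closures of three components cannot all meet the same three features, since that would give a plane drawing of $K_{3,3}$. So only $O(L^6)$ components have a closure that meets three or more features.

For any other component $F^*$, choose one obstacle of $\cO$ containing each feature that its closure meets. The boundary of $F^*$ lies in these obstacles and those of $\cN$. Hence $F^*$ is a face of their union, and it is kept.

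Each discarded component contains weight at most $\nu[F^*]\le1/R$, for a total of $O(L^{-2})$. Thickening members of $\cO$ loses at most $L\theta$.

Altogether, the lost polygons have $\omega$-weight at most $\sum_{v\in P}\omega(v)p(v)$. Since $1+2p(v)\le2$, the survivors have new weight at least
\[
\sum_{v\in P}(1+2p(v))\,\omega(v)-2\sum_{v\in P}\omega(v)p(v)=\omega(P).\qedhere
\]
\end{proof}

A path from the root makes at most $L/D=O(\lambda^5)$ jumps. Together they multiply weights by at most
\begin{equation}\label{eq:jumps}
\theta^{-L/D}=2^{O(\lambda^6)}\le n .
\end{equation}
Apart from jumps, a child has at most $2/R$ times the weight of its parent. The root has weight at most $n$, and every piece has weight at least $1$. So each path has at most $L/\lambda$ phases, and the tree is finite.

\begin{lemma}\label{lem:follow}
For a sufficiently large absolute constant $b$, the value $\val(V)$ is at least the number of leaves.
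\end{lemma}

\begin{proof}
Fix a path and an epoch with container $C$. Let $\cO_j$ be the obstacle set produced by phase $j$ of the epoch. Put $C$ in the header, along with the at most two old obstacles kept by phase $1$. Every obstacle kept by a later phase of the epoch is, after thickening, a member of $\cT(C)$ or one of these two.

So $\cO_j$ can be listed with $O(K\lambda^2)$ bits in a block that follows $\cO_{j^-}$. The chain $j,j^-,(j^-)^-,\dots$ has at most $\lambda+1$ nonzero terms. Hence $\cO_j$ has a code of length $O(L+K\lambda^3)=O(L)$. The same holds for the set of obstacles added on the way to any zone.

Thus every face of a piece, and every component of a zone, is a face of a state. These faces form a tree that refines the tree of pieces. The children of a face $X$ in this tree are distinct faces of a single state, and they lie in $X$.

We claim that if $V(X)\neq\emptyset$, then $\val(V(X))$ is at least the number of leaf pieces below $X$. This holds at a leaf piece. If a child $X'$ has $V(X')=V(X)$, then no other child contains a polygon, and the claim follows by induction. Otherwise it follows by induction from the recurrence in Algorithm 1.
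\end{proof}

\subsection{The Total Price of a Polygon}

\begin{lemma}\label{lem:price}
Let $v$ be the representative of a leaf. Number the phases that lead to this leaf $1,\dots,m$, and let $c_i(v)$ be the price of $v$ in phase $i$. Then $\sum_ic_i(v)=O(L\lambda)$.
\end{lemma}

\begin{proof}
Let $F_i$ be the face that phase $i$ produces on this path, and let $\nu_i$ be the measure it uses. The faces are nested and contain $v$. We have $\nu_i[F_i]\le1/R$, and $\nu_{i+1}\ge R\nu_i$ on the members of $I$ that meet $F_i$. For $i+8\le m$, it follows that
\begin{equation}\label{eq:light}
\nu_i[F_{i+8}]\le R^{-9}=\theta .
\end{equation}

Let $N_\sigma(i)$ be the set of polygons $u\in V(F_i)$ that have $r_\sigma(u)\ge r_\sigma(v)$ and whose base lies in the same lane as $y(v)$. These sets have the form $\mathrm{Top}(\cdot)$, contain $v$, and decrease with $i$. Hence
\[
\psi(i)=\log|N_-(i)|+\log|N_+(i)|
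\]
is nonincreasing and lies in $[0,2L]$.

Suppose that $i+8\le m$ and that the reference of phase $i$ was produced by phase $i'$. For $u\in N_\sigma(i+8)$, both $A_\sigma(u)$ and $\overline{y(u)y(v)}$ lie in $F_{i+8}$. By \eqref{eq:light}, every such $u$ is a $\sigma$-proxy for $v$ in phase $i$.

Take the lane of $y(v)$ in the reference, and $g=\lceil\log|N_\sigma(i')|\rceil$. The corresponding top set contains $N_\sigma(i+8)$ and has at most $2|N_\sigma(i')|$ elements. By Lemma \ref{lem:perm}, it has a proxy in position $O(L^3|N_\sigma(i')|/|N_\sigma(i+8)|)$. Therefore
\[
c_i(v)=O\bigl(\lambda+\psi(i')-\psi(i+8)\bigr).
\]

In the numbering of one epoch, the intervals $(i',i]$ are distinct dyadic intervals of length at most $L$. So each integer lies in at most $\lambda+9$ of the intervals $(i',i+8]$. These phases contribute $O(m\lambda+L\lambda)=O(L\lambda)$ in total.

The remaining phases are the last eight, and those whose number within their epoch is a power of two. There are $O(\lambda L/D)$ of them, and each contributes at most $\cm=O(D)$.
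\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stabbed}]
Let $v$ be the representative of a leaf. By Lemma \ref{lem:price}, the values $p(v)$ along its path sum to
\[
O(\lambda^2\cdot L\lambda/K)+1=O(\lambda^6).
\]
Together with \eqref{eq:jumps}, this shows that the final weight of $v$ is $2^{O(\lambda^6)}$. The weight of the whole leaf is at most $1/\theta$ times larger, which is again $2^{O(\lambda^6)}$.

By Lemma \ref{lem:weight}, the leaves have total weight at least $|I|=\alpha$. So there are at least $\alpha/2^{O(\lambda^6)}$ leaves, where $\lambda=\lceil\log\log n\rceil$. By Lemma \ref{lem:follow}, Algorithm 1 returns at least this many polygons whenever the event of Lemma \ref{lem:perm} holds.
\end{proof}

\end{document}
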